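\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Cost}{\operatorname{Cost}}
\newcommand{\J}{\mathcal J}
\newcommand{\C}{\mathcal C}
\newcommand{\K}{\mathcal K}
\newcommand{\ob}{\mathfrak o}
\newcommand{\up}{\mathsf u}
\newcommand{\dn}{\mathsf d}
\newcommand{\ru}{\rho^{\uparrow}}
\newcommand{\rd}{\rho^{\downarrow}}

\begin{document}

\title{The hydrodynamic limit of the two-dimensional box-ball system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
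The skew column RSK dynamics is an integrable extension of the box-ball system to many interacting lanes. We prove its hydrodynamic limit in two space dimensions, for general subcritical initial data varying both along and across the lanes. The macroscopic state is a profile that attaches to each point of the plane a function of two variables, the local surface tension of a ground state problem. We show that the initial profile determines the profile at every later time on the Euler scale, and we characterize the resulting flow by a closed system of variational conservation laws. The proof rests on a new family of exact invariants of the Fomin local rule, given by optimization over height functions with values in the filtrations of a vector space. These invariants can be localized to any window at any later time.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The box-ball system and its hydrodynamics}
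The box-ball system (BBS) \cite{TS} is a cellular automaton on a line whose states decompose into solitons. The number of solitons of each size is conserved, so the density of balls alone does not determine the large-scale motion. Generalized hydrodynamics \cite{BCDF,CDY} predicts what does: on the Euler scale, where space and time have the same large order $N$, the densities of all conserved quantities should evolve autonomously. This has been proved for hard rods \cite{BDS}, for the BBS \cite{CS}, and recently for the Toda lattice at small density \cite{AN}.

These systems are one-dimensional. In two dimensions, Biondini, Bonnemain, Doyon, El and Roberti \cite{BBDER} have proposed kinetic equations for gases of non-resonant line solitons of the KP-II equation. They leave open a rigorous derivation, as well as the description of resonant gases. We are not aware of a hydrodynamic limit from general initial data for an interacting integrable system in two space dimensions.

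\subsection{Overview}
Imamura, Mucciconi, Sasamoto and Scrimshaw \cite{IMSS} introduced a two-dimensional BBS, the \emph{skew column RSK dynamics}, on a cylinder of $2n$ lanes. They linearized it for finite configurations and raised the question of its long-time behavior under random data. We prove its hydrodynamic limit when the number of lanes is macroscopic or infinite.

The soliton data of \cite{IMSS} are described by loops around the whole cylinder, so they do not provide local densities in this regime. We use instead the surface tension of a ground state problem in which the balls are the weights. The main point is to show that this quantity closes under the dynamics.

The proof has three steps. We first construct exact conservation laws of arbitrary rank (Section~\ref{sec:cons}). We then show that their large-scale values depend only on the surface tension (Section~\ref{sec:hom}). Finally we show that these values determine the surface tension at any time (Section~\ref{sec:proof}).

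\subsection{The dynamics in the plane}
A \emph{configuration} is a map $\eta\colon\Z^2\to\{0,1\}$ with finitely many balls in each \emph{lane} $\eta(s,\cdot)$. At time $t\in\Z$, lane $s$ is \emph{rising} if $s+t$ is even and \emph{falling} otherwise. A configuration is always understood together with this labeling.

In one time step every rising lane $s$, with content $X$, interacts with the falling lane $s+1$, with content $Y$. Starting from $c_x=0$ far to the left, set
\begin{equation}\label{eq:rule}
c_x=\max\{0,c_{x-1}+X_x+Y_x-1\},\qquad X'_x=X_x+c_{x-1}-c_x,\qquad Y'_x=Y_x+c_{x-1}-c_x .
\end{equation}
Then $X'$ is placed in lane $s+1$ and $Y'$ in lane $s$. This is the two-lane box-ball map of \cite{IMSS}, a form of Fomin's growth rule for column insertion. Configurations of period $2n$ in $s$ give the skew column RSK dynamics, and configurations independent of $s$ give the BBS. Everything below applies to cylinders of any circumference.

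\subsection{Height functions and profiles}
A \emph{height function} is a map $h\colon\Z^2\to\Z$ that is nondecreasing in $s$ and satisfies
\[
\partial h(s,x):=h(s,x)-h(s,x-1)\in\{0,1\}.
\]
A ball at $z$ pays $\partial h(z)$ if its lane is rising and $1-\partial h(z)$ if its lane is falling. Let $\Cost(h;\Lambda)$ be the total paid by the balls in $\Lambda$.

Let $\Xi=(0,\infty)\times(0,1)$ be the set of \emph{slopes} $\xi=(p,q)$. For a bounded rectangle $Q\subset\R^2$ and a sequence of configurations $\eta^N$, put
\[
m_N(Q,\xi,\delta)=N^{-2}\min\bigl\{\Cost(h;NQ)\ :\ |h(z)-\xi\cdot z|\le\delta N\text{ for all }z\bigr\},
\]
where the cost is computed in $\eta^N$. Sequences may be indexed by any infinite set of integers $N$.

\begin{definition}[Profile]
The sequence $\eta^N$ has \emph{profile} $\sigma$ if, for every rectangle $Q$ and every rational $\xi\in\Xi$,
\[
\lim_{\delta\downarrow0}\liminf_{N}m_N(Q,\xi,\delta)=\lim_{\delta\downarrow0}\limsup_{N}m_N(Q,\xi,\delta)=\int_Q\sigma(\xi;u)\,du .
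\]
\end{definition}

Every sequence has a subsequence with a profile. A profile extends naturally to all $\xi\in[0,\infty)\times[0,1]$, and it contains the macroscopic densities of rising and falling balls as $\ru(u)=\sigma(p,1;u)$ and $\rd(u)=\sigma(p,0;u)$. These facts are proved in Section~\ref{sec:hom}.

\begin{remark}
Suppose all lanes carry one BBS state with soliton sizes $\mu_j$, and allow only $h$ with $h(s+2,x)=h(s,x)+k$. The increment of $h$ across a pair of lanes acts as a carrier of capacity $k$, and by \cite{FOY} the least cost per pair is $\sum_j(\mu_j-k)_+$. Thus $\sigma$ plays the role of the soliton distribution. We do not use this below.
\end{remark}

\begin{definition}[Admissibility]
A sequence with profile $\sigma$ is \emph{admissible} if it has the following two properties.
\begin{itemize}
\item It is \emph{confined}: for every $K$,
\[
\lim_{R\to\infty}\limsup_N N^{-2}\#\{\text{balls with }|s|\le KN,\ |x|>RN\}=0 .
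\]
\item It is \emph{subcritical}: $\inf_{\xi\in\Xi}\sigma(\xi;u)=0$ for almost every $u$.
\end{itemize}
In that case we also call $\sigma$ admissible.
\end{definition}

Subcriticality corresponds to the usual requirement that the BBS have density at most $1/2$; see Theorem~\ref{thm:random}.

\subsection{Main results}

\begin{theorem}[Hydrodynamic limit]\label{thm:main}
There are maps $(\Phi_t)_{t\ge0}$ on admissible profiles, with $\Phi_{t+t'}=\Phi_t\Phi_{t'}$, such that the following holds. If $\eta_0^N$ is admissible with profile $\sigma_0$, and $t_N\ge0$ are integers with $t_N/N\to t$, then $\eta^N_{t_N}$ is admissible with profile $\Phi_t\sigma_0$.
\end{theorem}

No smoothness, small density, randomness or local equilibrium is assumed.

We next state the equations that determine $\Phi_t$. A \emph{macroscopic height function} is a map $h\colon\R^2\to\R$, nondecreasing in $s$, with $0\le h(s,x')-h(s,x)\le x'-x$ for $x\le x'$. Functions monotone in each variable are differentiable almost everywhere \cite{CC}, so $\nabla h\in[0,\infty)\times[0,1]$ is defined almost everywhere.

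A \emph{valuation} on $W=\mathbb F_2^r$ assigns a real number $a(v)$ to each $v\ne0$, in such a way that every set $\{v:a(v)\ge m\}\cup\{0\}$ is a subspace. A \emph{height field} of rank $r$, lattice or macroscopic, is a family $H=(h_v)_{v\ne0}$ of height functions whose values at each point form a valuation. Its $k$-th \emph{sheet} $h^{(k)}$, for $1\le k\le r$, is the $(2^k-1)$-th largest of the $h_v$. Sheets are height functions. We set
\[
\Cost(H)=\sum_{k}\Cost(h^{(k)};\Z^2),\qquad \J_\sigma(H)=\sum_k\int_{\R^2}\sigma\bigl(\nabla h^{(k)}(u);u\bigr)\,du .
\]

An \emph{obstacle} $\ob$ consists of $W$, two valuations $a,b$, and two families of valuations $a_i\ge a$ and $b_j\ge b$. The families are nondecreasing step functions of $i,j\in\R$ with finitely many steps. Let $\C_t(\ob;\sigma)$ be the infimum of $\J_\sigma(H)$ over the macroscopic fields with
\begin{equation}\label{eq:feasible}
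\min\{x+a(v),\,b(v)\}\ \le\ h_v(s,x)\ \le\ \min\{x+a_{s-t}(v),\,b_{s+t}(v)\}.
\end{equation}
A sequence has \emph{bounded width} if its lanes $|s|>KN$ are empty for some $K$. A profile has bounded width if it vanishes for large $|s|$.

\begin{theorem}[Hydrodynamic equations]\label{thm:eq}
Let $\sigma_0$ be admissible of bounded width. Then $\sigma_t=\Phi_t\sigma_0$ is the unique admissible profile of bounded width such that
\begin{equation}\label{eq:hydro}
\C_t(\ob;\sigma_t)=\C_0(\ob;\sigma_0)\qquad\text{for every obstacle }\ob .
\end{equation}
For general admissible $\sigma_0$, we have $\Phi_t\sigma_0=\Phi_t(\sigma_0\mathbf 1_{|s|\le K})$ on $\{|s|<K-t\}$.
\end{theorem}

The proof recovers $\sigma_t$ from the right side of \eqref{eq:hydro} by explicit limits. The same equations recover $\sigma_0$ from $\sigma_t$, so no information is lost on the Euler scale. In rank one they give a formula of Hopf--Lax type for the ball densities.

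\begin{corollary}\label{cor:HL}
In the setting of \eqref{eq:hydro}, the densities at time $t$ satisfy
\[
\int_{-\infty}^{s_0}\Bigl(\int_{-\infty}^{x_0}\ru_t\,dx+\int_{x_0}^\infty\rd_t\,dx\Bigr)ds=\inf_h\int_{\R^2}\sigma_0(\nabla h(u);u)\,du .
\]
The infimum is over macroscopic height functions with $h\ge\min\{x-x_0,0\}$ everywhere, $h\le x-x_0$ for $s<s_0-t$, and $h\le0$ for $s<s_0+t$.
\end{corollary}

A random sequence is \emph{admissible in probability} with profile $\sigma$ if every subsequence has a further subsequence that is almost surely admissible with profile $\sigma$.

\begin{theorem}[Random initial data]\label{thm:random}
The following initial data are admissible in probability, with a deterministic profile $\sigma_0$.
\begin{enumerate}
\item[(I)] Finitely many disjoint rectangles $NQ$ are filled, each from its own mixing random field that is stationary under $2\Z\times\Z$. In each field the occupation probabilities of rising and falling sites satisfy $d^\uparrow+d^\downarrow\le1$. All other sites are empty.
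\item[(II)] The sites $z$ are occupied independently, with probability $d^\uparrow(z/N)$ or $d^\downarrow(z/N)$ according to the lane. These functions are continuous and compactly supported, and $d^\uparrow+d^\downarrow\le1$.
\end{enumerate}
Consequently $\eta^N_{\lfloor Nt\rfloor}$ is admissible in probability with profile $\Phi_t\sigma_0$. In particular its empirical ball densities converge in probability.
\end{theorem}

\subsection{Discussion}
The closest earlier work in method concerns the tropical octahedron recurrence. Starting from Speyer's matching formula \cite{Sp} and from \cite{NST}, Narayanan \cite{Na} obtains a variational limit for the values of the recurrence with GUE boundary data. This is analogous to Corollary~\ref{cor:HL}. Theorem~\ref{thm:main} determines the surface tension of the evolved state itself, for arbitrary admissible data.

Several of our ideas have precedents. Conservation of the spectral curve of a periodic dimer model \cite{GK} suggests the surface tension as the right variable. Optimization over subrepresentations, and its behavior under mutation, is studied in the theory of $F$-polynomials \cite{DWZ,Fei}; see \cite{JKS} for dimer algebras. The construction in Lemma~\ref{lem:loc} is modeled on Horrocks' correspondence between vector bundles and modules of finite length \cite{Ho}, written in Klyachko's language of filtrations \cite{Kl}. Section~\ref{sec:hom} uses the standard patching and blow-up methods of variational problems \cite{BD,CKP}. No result from these works is needed in the proofs.

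Our equations are in integrated form, and we do not derive a differential form for smooth profiles. We also make no claim about local statistics. The question in \cite{IMSS} about local equilibrium and last passage universality is therefore not settled here.

\section{Preliminaries}

\subsection{Height fields as families of subspaces}
Fix one lane of a height field and put
\[
U(\alpha,\beta)=\{v\neq0: h_v(\alpha-\beta)\ge-\beta\}\cup\{0\}.
\]
The conditions $0\le\partial h_v\le1$ say that the subspace $U(\alpha,\beta)$ is nondecreasing in $\alpha$ and in $\beta$. Monotonicity in $s$ says that $U$ grows from lane to lane. Conversely, every such family that runs from $0$ to $W$ along each \emph{diagonal} $\alpha-\beta=x$ comes from a height field. The same holds for macroscopic fields, with $\alpha,\beta$ real and $U$ right-continuous. We use the two descriptions interchangeably.

The sheets are read from the dimensions:
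\begin{equation}\label{eq:dim}
\dim U(\alpha,\beta)=\#\{k:h^{(k)}(\alpha-\beta)\ge-\beta\}.
\end{equation}
Hence a ball at $x$ pays $\up_x(U)$ in a rising lane and $\dn_x(U)$ in a falling lane, where
\begin{equation}\label{eq:ud}
\begin{aligned}
\up_x(U)&=\sum_{\alpha-\beta=x}\dim\frac{U(\alpha,\beta)}{U(\alpha-1,\beta)}=\sum_k\partial h^{(k)}(x),\\
\dn_x(U)&=\sum_{\alpha-\beta=x}\dim\frac{U(\alpha,\beta+1)}{U(\alpha,\beta)}=r-\up_x(U).
\end{aligned}
\end{equation}

Valuations $a,b$ correspond to filtrations $A(\alpha)=\{a\ge-\alpha\}\cup\{0\}$ and $B(\beta)=\{b\ge-\beta\}\cup\{0\}$. The bounds $h_v\le x+a(v)$, $h_v\le b(v)$ and $h_v\ge\min\{x+a(v),b(v)\}$ mean, respectively,
\[
U\subset A(\alpha),\qquad U\subset B(\beta),\qquad U\supset A(\alpha)\cap B(\beta).
\]
The pointwise minimum of two valuations is a valuation. So is the image of a valuation under a nondecreasing function.

\subsection{Truncation and additivity}

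\begin{lemma}\label{lem:trunc}
On one lane of a lattice field, replace each $h_v$ by $\min\{h_v,x+a(v)\}$, or each $h_v$ by $\min\{h_v,b(v)\}$, where $a,b$ are integer valuations. If no value decreases by more than $\Delta$, the cost of the lane changes by at most $r\Delta$.
\end{lemma}

\begin{proof}
In the first case the new lane is $\widetilde U=U\cap A(\alpha)$. Each quotient in $\dn_x(\widetilde U)$ embeds in the corresponding quotient in $\dn_x(U)$. Thus $\up_x(\widetilde U)-\up_x(U)\ge0$ for all $x$. These numbers are the increments of $\sum_k(\tilde h^{(k)}-h^{(k)})$, which takes values in $[-r\Delta,0]$. So they sum to at most $r\Delta$. The second case is symmetric.
\end{proof}

For an interval of lanes $I$, write $\J_\sigma(U;I)$ for the part of $\J_\sigma$ coming from $I\times\R$.

\begin{lemma}\label{lem:add}
If macroscopic fields satisfy $\sum_i\dim U_i=\sum_j\dim U'_j$ on the lanes in $I$, then $\sum_i\J_\sigma(U_i;I)=\sum_j\J_\sigma(U_j';I)$.
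\end{lemma}

\begin{proof}
By \eqref{eq:dim} the two sides have the same multiset of sheet values at each point. Two height functions have the same gradient almost everywhere on the set where they agree.
\end{proof}

\section{Conservation laws of arbitrary rank}\label{sec:cons}

Let $\ob$ be an obstacle with integer valuations. A lattice field is \emph{feasible at time $t$} if it satisfies the lower bound in \eqref{eq:feasible}, the bound $h_v\le x+a_{s-t}(v)$ on rising lanes, and the bound $h_v\le b_{s+t}(v)$ on falling lanes. Every lane lies below a rising lane and below a falling lane, so $h_v-\min\{x,0\}$ is bounded for feasible fields.

\begin{theorem}\label{thm:cons}
Let $\eta_t$ be a trajectory with finitely many balls. The least cost in $\eta_t$ of a field that is feasible at time $t$ does not depend on $t$.
\end{theorem}

This follows from a statement about two lanes.

\begin{lemma}\label{lem:flip}
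Let $X,Y,X',Y',c$ be as in \eqref{eq:rule}. Let $F\subset G$ be two lanes of a field, with heights $f_v\le g_v$ and with $g_v-f_v$ bounded. Suppose $F\subset A(\alpha)$ and $G\subset B(\beta)$. Then there are lanes $F\subset F'\subset G'\subset G$ with $F'\subset B(\beta)$, $G'\subset A(\alpha)$ and
\begin{equation}\label{eq:flip}
\sum_x\bigl(Y'_x\dn_x(F')+X'_x\up_x(G')\bigr)\le\sum_x\bigl(X_x\up_x(F)+Y_x\dn_x(G)\bigr).
\end{equation}
\end{lemma}

\begin{proof}
Let $\Gamma$ be an integer bound on $g_v-f_v$. Choose $x_0<x_1$ so that all balls of $X,Y,X',Y'$ lie in $(x_0,x_1]$. Then $c_{x_0}=c_{x_1}=0$. Put
\[
w_x=\sum_{\alpha-\beta=x}\dim G(\alpha,\beta)/F(\alpha,\beta).
\]
Consider all nested pairs that lie between $F$ and $G$, whose first member is contained in $A(\alpha)$, and for which the right side of \eqref{eq:flip} is no larger. Replace $(F,G)$ by one of these that minimizes $\sum_{x=x_0-\Gamma}^{x_1}w_x$.

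\emph{Step 1: consequences of minimality.} Let $\alpha-\beta=x\in[x_0-\Gamma,x_1]$. We claim that
\begin{align}
X_x=0&\ \Longrightarrow\ G(\alpha,\beta)\cap F(\alpha,\beta+1)=F(\alpha,\beta),\label{eq:i}\\
Y_x=0&\ \Longrightarrow\ G(\alpha,\beta)=F(\alpha,\beta)+G(\alpha-1,\beta).\label{eq:ii}
\end{align}

Suppose $X_x=0$ and $v\in G(\alpha,\beta)\cap F(\alpha,\beta+1)$ is not in $F(\alpha,\beta)$. Adjoin $v$ to $F(\alpha',\beta)$ for all $\alpha'\ge\alpha$. The new family is nondecreasing and lies in $G$ and in $A$. Its dimension has grown by one exactly on an interval $\alpha\le\alpha'<\alpha_1$ of row $\beta$. By \eqref{eq:ud} the cost changes by $X_x-X_{\alpha_1-\beta}\le0$, where the last term is absent if $\alpha_1=\infty$. Since $w_x$ drops, this contradicts minimality.

Suppose $Y_x=0$ and the equality in \eqref{eq:ii} fails. Take a linear form $\lambda$ that vanishes on $F(\alpha,\beta)+G(\alpha-1,\beta)$ but not on $G(\alpha,\beta)$. Intersect $G(\alpha,\beta')$ with $\ker\lambda$ for all $\beta'\le\beta$. The new family is nondecreasing and contains $F$. Its dimension has dropped by one exactly on an interval $\beta_1<\beta'\le\beta$ of column $\alpha$. The cost changes by $Y_x-Y_{\alpha-\beta_1}\le0$, which again contradicts minimality.

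\emph{Step 2: the carrier bounds the gap.} Let $\gamma_x=\max_v(g_v(x)-f_v(x))$. This is the least $n\ge0$ such that $G(\alpha,\beta)\subset F(\alpha+n,\beta+n)$ along the diagonal $x$. We claim that for $x_0-\Gamma<x\le x_1$,
\begin{equation}\label{eq:gap}
\gamma_x\le\max\{0,\gamma_{x-1}+X_x+Y_x-1\}.
\end{equation}
Put $n=\gamma_{x-1}$ and let $\alpha-\beta=x$. On the diagonal $x-1$ we have
\[
G(\alpha,\beta+1)\subset F(\alpha+n,\beta+n+1),\qquad G(\alpha-1,\beta)\subset F(\alpha+n-1,\beta+n).
\]
The first inclusion always gives $\gamma_x\le n+1$. If $X_x=0$, the first inclusion and \eqref{eq:i} at $(\alpha+n,\beta+n)$ give $\gamma_x\le n$. If $Y_x=0$, the second inclusion and \eqref{eq:ii} give $\gamma_x\le n$. Finally let $X_x=Y_x=0$ and $n\ge1$. By \eqref{eq:i},
\[
G(\alpha-1,\beta)\subset F(\alpha+n-1,\beta+n)\cap G(\alpha+n-1,\beta+n-1)=F(\alpha+n-1,\beta+n-1),
\]
and \eqref{eq:ii} then gives $\gamma_x\le n-1$. This proves \eqref{eq:gap}.

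Since $\gamma_{x_0-\Gamma}\le\Gamma$ and there are no balls at sites $x\le x_0$, we get $\gamma_{x_0}=0$. Comparison with \eqref{eq:rule} now gives $\gamma_x\le c_x$ on $[x_0,x_1]$. In particular $F=G$ on the diagonals $x_0$ and $x_1$.

\emph{Step 3: exchanging the lanes.} Let $F'=F$. Let $G'=G$ on the diagonals in $[x_0,x_1]$, and $G'=F$ on all others. Then $F'\subset G\subset B$. For large $\beta'$ we have
\[
G'(\alpha,\beta)\subset G'(\alpha,\beta')=F(\alpha,\beta')\subset A(\alpha).
\]
Use $\dn_x=r-\up_x$, $\sum Y'_x=\sum Y_x$ and $\up_x(G)-\up_x(F)=w_x-w_{x-1}$. The left side of \eqref{eq:flip} minus the right side is then
\[
\sum_{x_0<x\le x_1}e_x\,(w_x-w_{x-1}),\qquad e_x=X'_x+Y_x=X_x+Y'_x=X_x+Y_x+c_{x-1}-c_x .
\]
By \eqref{eq:rule}, $e_x=1$ unless $X_x=Y_x=c_{x-1}=c_x=0$. In that case $w_{x-1}=w_x=0$ by Step 2. So the sum equals $w_{x_1}-w_{x_0}=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cons}]
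Take a field that is feasible at time $t$ and apply Lemma~\ref{lem:flip} to every interacting pair of lanes. Each new pair lies between the two old lanes, so the result is a field satisfying the lower bound. The labels $s-t$ of rising lanes and $s+t$ of falling lanes move with the lane contents. Hence the new field is feasible at time $t+1$, and its cost is no larger.

For the reverse inequality, note from \eqref{eq:rule} that $c_{x-1}=\max\{0,c_x+X'_x+Y'_x-1\}$. So the inverse dynamics is the same rule, run from right to left. Exchanging $\alpha$ and $\beta$ interchanges $\up_x$ with $\dn_{1-x}$, and it interchanges the two kinds of upper bound. Thus Lemma~\ref{lem:flip} also applies to the inverse step.
\end{proof}

\section{Homogenization}\label{sec:hom}

Throughout, $C$ denotes an absolute constant, and $\Xi_\vartheta=[\vartheta,1/\vartheta]\times[\vartheta,1-\vartheta]$ for $0<\vartheta<1/2$.

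\subsection{Patching and compactness}

\begin{lemma}\label{lem:patch}
Let $\Lambda$ be a lattice rectangle, $\lambda$ an affine function with slope in $\Xi_\vartheta$, and $\Delta\ge1$. Let $H$ be a field each of whose components stays, throughout $\Lambda$, above, inside or below the band $[\lambda-\Delta,\lambda+\Delta]$. Let $g$ be a height function that stays in the band on $\Lambda$.

Then the components in the band can be modified in the interior of $\Lambda$, keeping them in the band and keeping $H$ a field, so that they all equal $g$ at distance at least $6\Delta/\vartheta$ from the boundary of $\Lambda$.
\end{lemma}

\begin{proof}
Let $d(z)$ be the $\ell^\infty$ distance from $z$ to the boundary layer of $\Lambda$. Put $d_0=\lceil(\Delta+1)/\vartheta\rceil$ and $\theta(z)=\vartheta|d(z)-d_0|$. Both $\lfloor\lambda-\theta\rfloor$ and $\lfloor\lambda+\theta\rfloor$ are height functions on $\Lambda$. Let $\Pi_z$ be the projection onto the interval between their values at $z$.

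Replace each component in the band by $\Pi_z(h_v(z))$ where $d\le d_0$, and by $\Pi_z(g(z))$ where $d\ge d_0$. The two formulas agree where $d=d_0$, and each is a median of three height functions. So the result is a height function, and it stays in the band. Where $d=0$ or $d\ge2d_0$, the projection fixes the whole band. At each site we have applied a nondecreasing map to a valuation, so $H$ remains a field.
\end{proof}

\begin{proposition}\label{prop:compact}
Every sequence has a subsequence with a profile. A sequence has profile $\sigma$ if and only if $\sigma$ is its only subsequential profile.

If it has profile $\sigma$, then for each rectangle $D$ and rational $\xi\in\Xi$ there are height functions $g_N^\xi$ with
\begin{equation}\label{eq:rec}
\sup_z|g^\xi_N(z)-\xi\cdot z|=o(N),\qquad N^{-2}\Cost(g_N^\xi;NQ)\to\int_Q\sigma(\xi;u)\,du
\end{equation}
for all rectangles $Q\subset D$.
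\end{proposition}

\begin{proof}
Pass to a subsequence along which $m_N(Q,\xi,\delta)$ converges for all rational $Q,\xi,\delta$. Let $m(Q,\xi)$ be the increasing limit as $\delta\downarrow0$. If $Q$ is split into two rectangles $Q_1,Q_2$, then clearly $m(Q,\xi)\ge m(Q_1,\xi)+m(Q_2,\xi)$. By Lemma~\ref{lem:patch}, a minimizer for $Q_2$ can be patched into one for $Q_1$ at an extra cost $O(\delta N^2)$. So equality holds. As $0\le m(Q,\xi)\le|Q|$, the set function $m(\cdot,\xi)$ has a density in $[0,1]$, which is the profile.

The second assertion follows from the monotonicity of $m_N$ in $\delta$ by a diagonal argument. For the third, take minimizers for $m_N(D,\xi,\delta_N)$ with $\delta_N\downarrow0$ slowly. Their rescaled cost on $D$ tends to $\int_D\sigma(\xi;u)\,du$. On every subrectangle it is asymptotically at least the corresponding integral, which forces \eqref{eq:rec}.
\end{proof}

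In the rest of this section we fix a sequence with profile $\sigma$. For any height function,
\begin{equation}\label{eq:frozen}
\begin{aligned}
|\Cost(h;\Lambda)-\#\{\text{falling balls in }\Lambda\}|&\le\textstyle\sum_\Lambda\partial h,\\
|\Cost(h;\Lambda)-\#\{\text{rising balls in }\Lambda\}|&\le\textstyle\sum_\Lambda(1-\partial h).
\end{aligned}
\end{equation}
Apply this to $g_N^\xi$ and let $q$ tend to $0$ or $1$. It follows that the rescaled numbers of falling and rising balls converge to integrals of densities $\rd$ and $\ru$, and that
\begin{equation}\label{eq:ends}
|\sigma(p,q;u)-\rd(u)|\le q,\qquad|\sigma(p,q;u)-\ru(u)|\le1-q,\qquad 0\le\sigma\le\ru+\rd .
\end{equation}
Adding a nondecreasing function of $s$ to $h$ does not change its cost. Hence $\sigma$ is nonincreasing in $p$.

\subsection{The variational limit}
We write $h_N\to h$ on $D$ if $h_N(\lfloor Nu\rfloor)/N\to h(u)$ for all $u\in D$. Each site costs at most $1$. So, along a subsequence, the rescaled cost of $h_N$ converges weakly to a \emph{cost density} $f$ with values in $[0,1]$.

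\begin{lemma}\label{lem:key}
Let $h_N\to h$ on an open rectangle $D$, with cost density $f$. Let $\xi\in\Xi_\vartheta$ be rational and $\kappa>0$. Then $f\ge\sigma(\xi;\cdot)-C\kappa/\vartheta$ almost everywhere on $\{u\in D:|\nabla h(u)-\xi|<\kappa\}$.
\end{lemma}

\begin{proof}
Let $S$ be a measurable subset of this set, with closure in $D$. Call a dyadic square $Q$ of side $\ell$ \emph{good} if it has two properties. At least half of its area lies in $S$, and on the concentric square of side $2\ell$ the function $h$ is within $3\kappa\ell$ of an affine function of slope $\xi$. By differentiability and the Lebesgue density theorem, the union $S_\ell$ of the good squares tends to $S$ in measure as $\ell\to0$.

Fix a small $\ell$. The $h_N$ are monotone in both variables, so they are controlled by their values on a fine finite grid. For large $N$ and each good $Q$, the function $h_N$ is therefore within $4\kappa\ell N$ of an affine function of slope $\xi$ on $NQ$. Shift $h_N$ by an integer and patch it into $g_N^\xi$ on each good square, using Lemma~\ref{lem:patch}. This gives
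\[
\liminf_Nm_N(D,\xi,5\kappa\ell)\le\int_{D\setminus S_\ell}\sigma(\xi;u)\,du+\int_{S_\ell}f+C\kappa|S_\ell|/\vartheta .
\]
As $\ell\to0$ the left side tends to $\int_D\sigma(\xi;u)\,du$. Hence $\int_Sf\ge\int_S\sigma(\xi;u)\,du-C\kappa|S|/\vartheta$, and $S$ was arbitrary.
\end{proof}

Take $h_N=g_N^{\xi'}$ in the lemma. It shows that, for almost every $u$, the function $\sigma(\cdot;u)$ is $C/\vartheta$-Lipschitz on the rational points of $\Xi_\vartheta$. We extend it to $\Xi$ by continuity, to $q\in\{0,1\}$ by \eqref{eq:ends}, and to $p=0$ by the monotone limit $p\downarrow0$.

\begin{proposition}\label{prop:gamma}
Let $D$ be an open rectangle.
\begin{enumerate}
\item[(a)] If $h_N\to h$ on $D$, then $\liminf_N N^{-2}\Cost(h_N;ND)\ge\int_D\sigma(\nabla h;u)\,du$.
\item[(b)] Let $H$ be a macroscopic field and $\varepsilon>0$. For large $N$ there are lattice fields $H_N$ with $|h_{N,v}(z)-Nh_v(z/N)|\le\varepsilon N$ for all $v,z$, such that
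\[
\limsup_NN^{-2}\sum_k\Cost(h_N^{(k)};ND)\le\sum_k\int_D\sigma(\nabla h^{(k)};u)\,du+\varepsilon .
\]
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Pass to a subsequence that attains the lower limit and has a cost density $f$. By Lemma~\ref{lem:key}, $f\ge\sigma(\nabla h;\cdot)$ almost everywhere on $\{\nabla h\in\Xi\}$. By \eqref{eq:frozen}, $|f-\rd|\le\partial_xh$ and $|f-\ru|\le1-\partial_xh$. This covers the points where $\partial_xh\in\{0,1\}$. For the points where $\partial_sh=0$, apply the first case to $h_N+\lfloor\varepsilon s\rfloor$, which has the same cost, and let $\varepsilon\downarrow0$.

(b) Add to all components of $H$ a nondecreasing function of $s$, bounded by $\varepsilon/2$, with constant positive slope across $D$. This does not increase the right side. We can then choose $\vartheta$ so that, outside a subset of $D$ of arbitrarily small area, the gradient of every sheet either lies in $\Xi_{2\vartheta}$ or has $q\in\{0,1\}$. Start from the lattice field $\lfloor Nh_v(z/N)\rfloor$ and fix a small $\kappa<\vartheta$.

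At almost every point all the $h_v$ are differentiable, and components with the same value have the same gradient. Call a dyadic square $Q\subset D$ of side $\ell$ \emph{good} if it contains such a point $u_Q$ with the following properties.
\begin{itemize}
\item On $\overline Q$, each $h_v$ is within $\kappa\ell$ of its tangent plane at $u_Q$, and distinct tangent planes are more than $\ell$ apart.
\item The slope of each tangent plane lies in $\Xi_{2\vartheta}$ or has $q\in\{0,1\}$.
\item On all but a fraction $\kappa$ of $Q$, the gradient of each sheet is within $\kappa$ of its value at $u_Q$.
\end{itemize}
Measurable functions are approximately continuous almost everywhere. So, as $\ell\to0$, the good squares cover $D$ apart from the small subset above and a set of vanishing area.

Fix a good $Q$ and one of its tangent planes. If the slope lies in $\Xi_{2\vartheta}$, choose a rational $\xi$ within $\kappa$ of it. By Lemma~\ref{lem:patch} with $\Delta=4\kappa\ell N$, we can replace all components near this plane by one integer shift of $g_N^\xi$, outside a collar in $NQ$. Each sheet near the plane then has asymptotic rescaled cost on $Q$ at most
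\[
\int_Q\sigma(\xi;u)\,du+C\kappa\ell^2/\vartheta\le\int_Q\sigma(\nabla h^{(k)};u)\,du+C\kappa\ell^2/\vartheta .
\]
If the slope has $q=0$, we change nothing. By \eqref{eq:frozen} and \eqref{eq:ends}, the rescaled cost of the sheet and $\int_Q\sigma(\nabla h^{(k)};u)\,du$ are both within $C\kappa\ell^2$ of $\int_Q\rd$. The case $q=1$ is the same.

Do this for every plane and every good square. The rest of $D$ costs at most $r$ times its area. Choosing $\vartheta$, then $\kappa$, then $\ell$ small proves (b).
\end{proof}

By (b), a diagonal argument and (a), the functional $h\mapsto\int_D\sigma(\nabla h;u)\,du$ is lower semicontinuous under uniform convergence on $D$.

For an obstacle $\ob$, let $\ob^N$ be the integer obstacle with valuations $\lfloor Na\rfloor$, $\lfloor Nb\rfloor$, $\lfloor Na_{i/N}\rfloor$ and $\lfloor Nb_{j/N}\rfloor$.

\begin{proposition}\label{prop:charges}
Let $\eta^N$ be configurations at times $t_N$, where $t_N/N\to t$. Suppose they are confined, have bounded width and have profile $\sigma$. Then $N^{-2}$ times the least cost of a field feasible for $\ob^N$ at time $t_N$ converges to $\C_t(\ob;\sigma)$.
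\end{proposition}

\begin{proof}
The rescaled minimizers are locally bounded, monotone in $s$ and Lipschitz in $x$. By Helly's theorem, any subsequence has a further subsequence converging pointwise to a macroscopic field. The limit satisfies \eqref{eq:feasible} except on finitely many lines $s=\mathrm{const}$. Taking its minimum with the upper bound corrects this without changing $\J_\sigma$. Proposition~\ref{prop:gamma}(a), applied to each sheet, gives the lower bound.

Conversely, let $H$ satisfy \eqref{eq:feasible}. Take $D$ so large that at most $\varepsilon N^2$ balls lie outside $ND$, and take $H_N$ from Proposition~\ref{prop:gamma}(b). Add $\lceil\varepsilon N\rceil$ to all heights, so that the lower obstacle is respected. Then take the minimum, on every lane, with both upper obstacles of $\ob^N$ at time $t_N$. The result is feasible.

On all but $o(N)$ lanes the last operation lowers the heights by at most $3\varepsilon N$. There are $O(N)$ nonempty lanes, so by Lemma~\ref{lem:trunc} this changes the cost by $O(\varepsilon N^2)$. The exceptional lanes contain $o(N^2)$ balls, by confinement. Letting $\varepsilon\to0$ gives the upper bound.
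\end{proof}

\section{The hydrodynamic limit}\label{sec:proof}

In Sections~\ref{ss:prop} and~\ref{ss:loc} all sequences and profiles have bounded width. For admissible profiles, $\ru+\rd$ is then integrable.

\subsection{Propagation of admissibility}\label{ss:prop}

\begin{lemma}\label{lem:cheap}
Let $\sigma$ be admissible and $\varepsilon>0$. There are a square $D$ and a macroscopic height function $\phi$ such that every height function equal to $\phi+\mathrm{const}$ on $D$ has $\J_\sigma\le\varepsilon$.
\end{lemma}

\begin{proof}
Choose $D$ so that $\ru+\rd$ has integral at most $\varepsilon/2$ outside $D$. By subcriticality and monotonicity in $p$, there are $P>0$ and a finitely valued measurable function $q(u)\in(0,1)$ with $\int_D\sigma(P,q(u);u)\,du<\varepsilon/2$. By approximation we may take $q$ constant on the cells of a grid of some mesh $\ell$, and equal to $1/2$ outside $D$. Put
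\[
\phi(s,x)=Ps+\int_0^xq(s,y)\,dy+L\lfloor s/\ell\rfloor ,
\]
with $L$ large enough to make $\phi$ nondecreasing in $s$. Then $\nabla\phi=(P,q(u))$ almost everywhere.
\end{proof}

\begin{proposition}\label{prop:propagate}
Let $\eta_0^N$ be admissible with profile $\sigma_0$, and let $t_N\ge0$ with $t_N/N\to t$. Then $\eta^N_{t_N}$ is confined. Each of its subsequential profiles $\sigma$ is subcritical and satisfies $\C_t(\ob;\sigma)=\C_0(\ob;\sigma_0)$ for all $\ob$.
\end{proposition}

\begin{proof}
Take $D$ and $\phi$ from Lemma~\ref{lem:cheap} for $\sigma_0$. Choose numbers $a\le a'$ and $b$ such that $x+a\le\phi\le\min\{x+a',b\}$ on $D$. Let $\ob_\varepsilon$ be the rank one obstacle with lower data $a,b$ and with $a_i\equiv a'$, $b_j\equiv b$. The median of $\phi$ and the two bounds in \eqref{eq:feasible} equals $\phi$ on $D$. Hence $\C_0(\ob_\varepsilon;\sigma_0)\le\varepsilon$.

By Proposition~\ref{prop:charges} and Theorem~\ref{thm:cons}, there is a feasible height function at time $t_N$ with cost at most $(\varepsilon+o(1))N^2$. It is constant for $x\ge N(b-a)+1$, so every falling ball beyond this point pays $1$. Hence there are at most $(\varepsilon+o(1))N^2$ such balls.

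By \eqref{eq:rule}, each interaction adds $c_y\ge0$ balls to the part $x>y$ of both lanes. So the numbers of rising and of falling balls in $\{x>y\}$ differ by a constant in time, and the number of balls in $\{x\le y\}$ never increases. Together with the initial confinement, this proves confinement at time $t_N$.

Now Proposition~\ref{prop:charges} applies at both times, and Theorem~\ref{thm:cons} gives $\C_t(\ob;\sigma)=\C_0(\ob;\sigma_0)$. In particular $\int\inf_\xi\sigma(\xi;u)\,du\le\C_t(\ob_\varepsilon;\sigma)\le\varepsilon$ for every $\varepsilon$. So $\sigma$ is subcritical.
\end{proof}

\subsection{Localization}\label{ss:loc}

\begin{proposition}\label{prop:unique}
For each $t$, the numbers $\C_t(\ob;\sigma)$ determine the admissible profile $\sigma$.
\end{proposition}

Fix $t$, write $\J=\J_\sigma$, and call a quantity \emph{determined} if it is a function of these numbers. A \emph{staircase} is a height function of the form
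\[
\varphi(x)=\max_{1\le k\le m}\min\{x-\alpha_k,-\beta_k\}.
\]
Equivalently, $\varphi$ has finitely many linear pieces of slope $0$ or $1$, the first of slope $1$ and the last of slope $0$. In the $(\alpha,\beta)$ plane it corresponds to the union of the quadrants with corners $(\alpha_k,\beta_k)$.

\begin{lemma}\label{lem:rankone}
The function $\ru-\rd$ is determined. So is $\J(\varphi;I)$, for every staircase $\varphi$ and every interval of lanes $I$.
\end{lemma}

\begin{proof}
Take $r=1$, $a=-x_0$ and $b=0$. Let $a_{s-t}=a$ and $b_{s+t}=b$ for $s<s_0$, and let both equal a large number $R$ for $s\ge s_0$. Then \eqref{eq:feasible} forces $h=\min\{x-x_0,0\}$ for $s<s_0$. By Lemma~\ref{lem:cheap}, the cost of the other lanes can be made arbitrarily small when $R$ is large. Therefore
\begin{equation}\label{eq:tau}
\lim_{R\to\infty}\C_t(\ob;\sigma)=\int_{-\infty}^{s_0}\Bigl(\int_{-\infty}^{x_0}\ru\,dx+\int_{x_0}^\infty\rd\,dx\Bigr)ds .
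\end{equation}
Differentiating gives $\ru-\rd$, and letting $x_0\to-\infty$ gives $\int_{I\times\R}\rd$. Finally,
\[
\J(\varphi;I)=\int_{I\times\R}\bigl(\rd+(\ru-\rd)\varphi'\bigr).\qedhere
\]
\end{proof}

The next lemma is the reason for working in arbitrary rank. It realizes a ground state problem in any window, with any staircase boundary data, by conserved quantities.

\begin{lemma}\label{lem:loc}
Let $\varphi^-\le\varphi^+$ be staircases that agree outside a bounded interval, and let $I=[s_1,s_2)$. Then
\[
\K(I,\varphi^-,\varphi^+)=\inf\{\J(h;I):\varphi^-\le h\le\varphi^+\}
\]
is determined.
\end{lemma}

\begin{proof}
Let $Z^-\subset Z^+$ be the unions of quadrants corresponding to $\varphi^-$ and $\varphi^+$. The set $Z^+\setminus Z^-$ is bounded. Let $(\alpha_k,\beta_k)$, $1\le k\le m$, be the corners of $Z^+$. In $V=\mathbb F_2^m$ put
\[
M(\alpha,\beta)=\operatorname{span}\{e_k:\alpha_k\le\alpha,\ \beta_k\le\beta\}.
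\]
For a closed increasing set $Z$ between $Z^-$ and $Z^+$, define $U_Z$ as follows. On $Z$ it equals $M$. Off $Z$ it is the subspace of vectors of even weight in $M$. Then $U_{Z^+}=M$. The nondecreasing families between $U_{Z^-}$ and $M$ are exactly the $U_Z$, and
\begin{equation}\label{eq:UZ}
\dim U_Z+\mathbf 1_{Z^-}=\dim U_{Z^-}+\mathbf 1_Z .
\end{equation}

The family $U_{Z^-}$ is constant on the cells of a finite grid. So there are finitely many vectors $v_n\in V$ and points $(\alpha'_n,\beta'_n)$ with
\[
U_{Z^-}(\alpha,\beta)=\operatorname{span}\{v_n:\alpha'_n\le\alpha,\ \beta'_n\le\beta\}.
\]
Let $W$ have a basis $(w_n)$. Let $\pi\colon W\to V$ be the surjection $w_n\mapsto v_n$, and let $E=\ker\pi$. Put
\[
A(\alpha)=\operatorname{span}\{w_n:\alpha_n'\le\alpha\},\qquad B(\beta)=\operatorname{span}\{w_n:\beta_n'\le\beta\}.
\]
Since $Z^+\setminus Z^-$ is bounded, $\pi A(\alpha)=U_{Z^-}(\alpha,\infty)=M(\alpha,\infty)$. Likewise $\pi B(\beta)=M(\infty,\beta)$. Hence
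\begin{equation}\label{eq:horrocks}
\pi(A\cap B)=U_{Z^-},\qquad \pi A\cap\pi B=M .
\end{equation}

For large $R$ define an obstacle $\ob_R$. Its lower data are $A$ and $B$. Its upper filtrations, for lane $s$ at time $t$, vanish at arguments below $-R$. At other arguments they are
\[
(A,\,B)\ \text{ for }s<s_1,\qquad (A+E,\,B+E)\ \text{ for }s\in I,\qquad (W,\,W)\ \text{ for }s\ge s_2 .
\]
We claim that
\begin{equation}\label{eq:loc}
\lim_{R\to\infty}\C_t(\ob_R;\sigma)=\J\bigl(A\cap B;(-\infty,s_1)\bigr)+\J(U_{Z^-};I)-\J(\varphi^-;I)+\K(I,\varphi^-,\varphi^+).
\end{equation}
The sheets of $A\cap B$ and of $U_{Z^-}$ are staircases. So the lemma follows from \eqref{eq:loc} and Lemma~\ref{lem:rankone}.

Let $U$ satisfy \eqref{eq:feasible} for $\ob_R$. For $s<s_1$ it equals $A\cap B$. For $s\in I$, \eqref{eq:horrocks} gives $U_{Z^-}\subset\pi U\subset M$. Thus $\pi U=U_Z$, where $Z$ corresponds to a height function $h$ between $\varphi^-$ and $\varphi^+$. We have $\dim U=\dim(U\cap E)+\dim\pi U$. By Lemma~\ref{lem:add} and \eqref{eq:UZ},
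\begin{equation}\label{eq:split}
\J(U;I)=\J(U\cap E;I)+\J(U_{Z^-};I)-\J(\varphi^-;I)+\J(h;I).
\end{equation}
Costs are nonnegative, so this proves the inequality $\ge$ in \eqref{eq:loc}.

Conversely, take $h$ between $\varphi^-$ and $\varphi^+$, with corresponding sets $Z$. Choose $R_0$ so that all the corners above have both coordinates at least $-R_0$. By Lemma~\ref{lem:cheap}, for large $R$ there is a height function $\phi$ with
\[
R_0+\min\{x,0\}\le\phi\le R+\min\{x,0\},\qquad\J(\phi)\le\varepsilon .
\]
Put $U=A\cap B$ for $s<s_1$. For $s\ge s_1$, put $U=0$ where $\phi(s,\alpha-\beta)<-\beta$. At the remaining points put $U=\pi^{-1}(U_Z)$ if $s\in I$, and $U=W$ if $s\ge s_2$.

The lower bound on $\phi$ ensures that $U$ is a field containing $A\cap B$, with $\pi U=U_Z$ on $I$. The upper bound on $\phi$ and \eqref{eq:horrocks} ensure that $U$ respects the upper filtrations. All sheets of $U\cap E$ on $I$, and all sheets of $U$ for $s\ge s_2$, equal $\phi$. They cost at most $\varepsilon\dim W$ in total. Now \eqref{eq:split} gives the inequality $\le$ in \eqref{eq:loc}.
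\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:unique}]
Fix a rectangle $Q=I\times J$ and a slope $\xi=(p,q)\in\Xi$. Cut $I$ into intervals $I_k=[s_k,s_k+\kappa)$ of small length $\kappa$. Choose a staircase $\psi$ within $\kappa^2$ of $qx$ on $J$. Let it have slope $0$ on the unit interval to the left of $J$, and slope $1$ on the unit interval to the right.

Put $\varphi_k^-=\psi+ps_k$. Let $\varphi_k^+$ be the smallest staircase above $\varphi_k^-$ that equals $\varphi^-_k+p\kappa$ on $J$. The two agree at distance more than $p\kappa$ from $J$, and $\varphi_k^+\le\varphi^-_{k+1}$. By Lemmas~\ref{lem:rankone} and~\ref{lem:loc}, the quantity
\[
T_\kappa=\sum_k\Bigl(\K(I_k,\varphi^-_k,\varphi^+_k)-\J(\varphi_k^-;I_k)\Bigr)+\int_Q(\ru-\rd)\psi'
\]
is determined. Competitors on different strips concatenate to a height function, and $\sigma(\nabla\varphi_k^-;\cdot)=\rd+(\ru-\rd)\psi'$. Therefore
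\[
T_\kappa=\inf_h\int_Q\bigl(\sigma(\nabla h;u)-\rd(u)\bigr)\,du+O(\kappa),
\]
where $h$ lies between $\varphi_k^-$ and $\varphi_k^+$ on each strip.

Every such $h$ is within $O(\kappa)$ of $\xi\cdot u$ on $Q$. By lower semicontinuity, $\liminf_{\kappa\to0} T_\kappa\ge\int_Q(\sigma(\xi;u)-\rd)\,du$.

For the upper bound fix $p'\in(0,p)$. For small $\kappa$, the function
\[
qx+ps_k+\tfrac12(p-p')\kappa+p'(s-s_k)
\]
lies between $\varphi_k^-$ and $\varphi^+_k$ on $I_k\times J$. Its median with these two functions is a competitor with gradient $(p',q)$ on $I_k\times J$. Letting $\kappa\to0$ and then $p'\uparrow p$, we conclude that
\[
\lim_{\kappa\to0}T_\kappa=\int_Q\bigl(\sigma(\xi;u)-\rd(u)\bigr)\,du .
\]
So $\sigma-\rd$ is determined. By subcriticality, $\rd=-\inf_\xi(\sigma-\rd)$. Hence $\sigma$ is determined.
\end{proof}

\subsection{Proof of the main results}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:eq}]
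Suppose first that $\eta^N_0$ has bounded width. Then so does $\eta^N_{t_N}$. By Proposition~\ref{prop:propagate}, every subsequential profile of $\eta^N_{t_N}$ is admissible and solves \eqref{eq:hydro}. By Proposition~\ref{prop:unique} there is at most one such solution, and it depends only on $\sigma_0$ and $t$. Call it $\Phi_t\sigma_0$. By Proposition~\ref{prop:compact}, the whole sequence $\eta^N_{t_N}$ has this profile.

In general, empty the lanes $|s|>KN$. The new sequence is admissible with profile $\sigma_0\mathbf 1_{|s|\le K}$. Information travels by at most one lane per step, so at time $t_N$ the lanes $|s|<KN-t_N$ are unchanged. Since $K$ is arbitrary, this defines $\Phi_t\sigma_0$ and proves its properties.

Finally, restart the dynamics at time $t_N$. If $t_N$ is odd, shift the lanes by one, which does not affect profiles. This gives $\Phi_{t+t'}=\Phi_{t'}\Phi_t$.
\end{proof}

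\begin{proof}[Proof of Corollary~\ref{cor:HL}]
Apply \eqref{eq:hydro} to the obstacles in \eqref{eq:tau}. At time $0$ they impose the constraints in the corollary, together with $h\le R+\min\{x,0\}$. Any $h$ satisfying the constraints in the corollary can be truncated at this last bound. For large $R$ the truncation changes $h$ only outside a large square, where the cost is small. Now let $R\to\infty$.
\end{proof}

\section{Random initial data}

\begin{proof}[Proof of Theorem~\ref{thm:random}]
The data in (I) and (II) are confined. Profiles are local, so for (I) it suffices to treat one stationary mixing field.

Fix a rational $\xi\in\Xi$. Let $e(\Lambda)$ be the least cost on a lattice rectangle $\Lambda$ among height functions equal to $\lfloor\xi\cdot z\rfloor$ outside the interior of $\Lambda$. This is subadditive and bounded by $|\Lambda|$. It is stationary and ergodic under a sublattice of finite index. By the multiparameter subadditive ergodic theorem \cite{AK} and stationarity, there is a constant $\sigma(\xi)$ such that $N^{-2}e(NQ)\to|Q|\sigma(\xi)$ in $L^1$ for every rectangle $Q$.

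Lemma~\ref{lem:patch} gives $m_N(Q,\xi,\delta)\ge N^{-2}e(NQ)-O(\delta)$, with a deterministic error. Tiling $Q$ by sufficiently small rectangles $Q'$ gives $m_N(Q,\xi,\delta)\le N^{-2}\sum_{Q'}e(NQ')$ for large $N$. So, almost surely along a further subsequence, the profile is the constant $\sigma(\xi)$.

To prove subcriticality, take a rational $q\in(0,1)$ within $\varepsilon$ of the interval $[d^\downarrow,1-d^\uparrow]$. Take $L$ with $qL\in\Z$, and cut all lanes into the same blocks of $L$ sites. In each block choose exactly $qL$ sites at which the height increases. Give priority to occupied sites in falling lanes and to empty sites in rising lanes. Normalize the heights to vanish at $x=0$, and add $Ls$ to lane $s$. The result is a height function within distance $L$ of $Ls+qx$.

A block with $n$ balls costs $(n-qL)_+$ in a falling lane and $(n-(1-q)L)_+$ in a rising lane. By the ergodic theorem along lanes, the mean cost per site is at most $\varepsilon+o(1)$ as $L\to\infty$. Hence $\inf_\xi\sigma(\xi)=0$.

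For (II), let $\sigma_d$ be the constant profile of the product measure with parameters $d=(d^\uparrow,d^\downarrow)$. Changing $\varepsilon N^2$ sites changes every $m_N$ by at most $\varepsilon$. Couple the data with product measures whose parameters are constant on small squares. It follows that the profile is $\sigma_{d(u)}(\xi)$, which is subcritical by (I).

The statements at time $\lfloor Nt\rfloor$ follow by applying Theorem~\ref{thm:main} along almost surely admissible subsequences.
\end{proof}

\end{document}
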